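\documentclass[a4paper,oneside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bfP}{\mathbf P}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calP}{\mathcal P}
\newcommand{\calR}{\mathcal R}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\Slab}{\mathrm{Slab}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}[1][]{\stackrel{#1}{\longleftrightarrow}}
\newcommand{\nlr}{\not\longleftrightarrow}

\title{Quasi-polynomial sharpness of the phase transition for Bernoulli percolation on $\Z^d$}
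\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a quantitative version of the sharpness of the phase transition for nearest-neighbour Bernoulli percolation on $\Z^d$, $d\ge3$. With $\ell(p)=\exp\big(C\log^2\frac2{|p-p_c|}\big)$, we obtain that
\begin{itemize}
\item for $p<p_c$, the cluster of the origin reaches distance $n$ with probability at most $e^{-n/\ell(p)}$;
\item for $p>p_c$, the mean-field lower bound holds, up to a factor $1/2$, inside a slab of thickness of order $\ell(p)$, and finite clusters have correlation length at most $\ell(p)$.
\end{itemize}
The previous bound on the correlation length in general dimension, due to Duminil-Copin, Kozma and Tassion, was $\exp(C|p-p_c|^{-2})$. The proof combines a sumset estimate with the recently established Kozma--Nitzan inequality.
\end{abstract}

\section{Statement of the result}

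\paragraph{Notation.}
Let $d\ge3$, and let $\bbP_p$ be the law of Bernoulli bond percolation with parameter $p$ on the nearest-neighbour lattice $\Z^d$. Set
\[
\Lambda_n=\{-n,\dots,n\}^d,\qquad \partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1},\qquad \Slab_n=\Z^2\times\{-n,\dots,n\}^{d-2}.
\]
We write $A\lr[D]B$ if some open path with all its vertices in $D$ goes from $A$ to $B$, and $A\lr[D]\infty$ if there is an infinite self-avoiding open path in $D$ starting from $A$. The set $D$ is omitted when it is $\Z^d$ or is clear from the context. We put $\pi_p(n)=\bbP_p[0\lr\partial\Lambda_n]$. For $A,B\subset\Z^d$, the sumset $\{a+b:a\in A,\,b\in B\}$ is denoted by $A+B$. Constants depend on $d$ only.

\paragraph{Phase transition.}
For a finite set $S\ni0$, let $\Delta S$ be the set of edges $\{x,y\}$ with $x\in S$ and $y\notin S$, and let
\[
\varphi_p(S)=p\sum_{\{x,y\}\in\Delta S}\bbP_p[0\lr[S]x].
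\]
Duminil-Copin and Tassion \cite{DT} showed that the critical parameter $p_c$ is the supremum of the values of $p$ for which $\varphi_p(S)<1$ for some $S$. Their theorem gives exponential decay of $\pi_p(n)$ for $p<p_c$, and the bound
\begin{equation}\label{eq:mf}
\bbP_p[0\lr\infty]\ge\frac{p-p_c}{p(1-p_c)}\qquad\text{for }p>p_c.
\end{equation}
It gives no control on the size of $S$ or on the rate of decay. We bound both, and we localize \eqref{eq:mf} to a slab.

\begin{theorem}\label{thm:main}
For every $d\ge3$ there is $C=C(d)<\infty$ such that the following holds with
\[
\ell(p):=\Big\lceil\exp\Big(C\log^2\frac{2}{|p-p_c|}\Big)\Big\rceil .
\]
\begin{enumerate}
\item\label{it:1} For $p<p_c$, some set $S$ with $0\in S\subset\Lambda_{\ell(p)}$ satisfies $\varphi_p(S)<\frac12$, and for all $n\ge1$,
\[
\bbP_p[0\lr\partial\Lambda_n]\le e^{-n/\ell(p)}.
\]
\item\label{it:2} For $p>p_c$,
\[
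\bbP_p\big[0\lr[\Slab_{\ell(p)}]\infty\big]\ge\frac12\cdot\frac{p-p_c}{p(1-p_c)}.
\]
\item\label{it:3} For $p>p_c$ and all $n\ge1$,
\[
\bbP_p[0\lr\partial\Lambda_n,\ 0\nlr\infty]\le 8d\,e^{-n/\ell(p)}.
\]
\end{enumerate}
\end{theorem}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item Sharpness goes back to Menshikov \cite{Men} and to Aizenman and Barsky \cite{AB}. Percolation in some slab for every $p>p_c$ is the theorem of Grimmett and Marstrand \cite{GM}.

\item The closest earlier result is that of Duminil-Copin, Kozma and Tassion \cite{DKT}. They proved that the correlation length $\xi_p$ (the inverse of the rate of decay in Items~\ref{it:1} and~\ref{it:3}) and the critical parameter of slabs satisfy
\[
\xi_p\le\exp\big(C|p-p_c|^{-2}\big),\qquad p_c(\Slab_n)\le p_c+\frac{C}{\sqrt{\log n}}.
\]
To our knowledge these were the best bounds valid in all dimensions. Theorem~\ref{thm:main} replaces them by
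\[
\xi_p\le\exp\Big(C\log^2\frac2{|p-p_c|}\Big),\qquad p_c(\Slab_n)\le p_c+2e^{-c\sqrt{\log n}}.
\]

\item One expects $\xi_p$ to be bounded by a power of $|p-p_c|^{-1}$, and we do not prove this. Polynomial bounds are known for $d=2$ \cite{Kes} and in high dimensions \cite{Hara,GHL}, so the interest of the theorem lies in the remaining dimensions, starting with $d=3$. The square in the exponent arises at a single place, the choice of scale in Section~\ref{sec:seeds}.

\item We use an inequality conjectured by Kozma and Nitzan \cite{KN}, who showed that it implies the absence of an infinite cluster at $p_c$. It was proved in 2026 \cite{Ant,OAI}; see \cite{BR,Gou} for expositions. Theorem~\ref{thm:main} concerns $p\ne p_c$ and gives no rate of decay at $p_c$ itself.

\item The new ingredients are a lower bound on the two-point function that is uniform over a wide range of scales (Lemma~\ref{lem:two}), and its consequence that large fully open boxes can be planted at a cost independent of their size (Lemma~\ref{lem:plant}). Several other ideas are borrowed. The comparison of two partial derivatives is in the spirit of Aizenman and Grimmett \cite{AG}. Using the two-point function to turn two nearby clusters into a pivotal edge is an idea of Cerf \cite{Cerf}. The tail estimate \eqref{eq:tail} is a simple case of an argument of Hutchcroft \cite{Hut}. Steering by quarter-faces is as in \cite{GM}, and the exploration of Section~\ref{sec:renorm} is adapted from \cite[Section~4]{KN}. The passage from slabs to Items~\ref{it:1} and~\ref{it:3} follows \cite{DKT} and \cite{CCN} respectively.
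\end{enumerate}

\section{Proof of the theorem}

All three items come from the following finite-size criterion, which is proved in Section~\ref{sec:crit}.

\begin{proposition}\label{prop:crit}
There are constants $k_0$ and $C_0$ such that for every integer $k\ge k_0$ one can find an integer $1\le N\le\exp(C_0\log^2k)$ with the following property. If $p\le1-3/k$ and $\pi_p(N)\ge1/k$, then
\[
\bbP_{p+3/k}\big[0\lr[\Slab_N]\infty\big]\ge\tfrac34\,\pi_p(N).
\]
\end{proposition}

We first derive the theorem from it. Besides \eqref{eq:mf} and the characterization of $p_c$, we use two inequalities from \cite[Section~2]{DT}: for $m,j\ge1$,
\begin{align}
\pi_p(jm)&\le\varphi_p(S)^{j-1}\qquad\text{if }0\in S\subset\Lambda_{m-1},\label{eq:sub}\\
\frac{d}{dp}\pi_p(m)&\ge\frac{1-\pi_p(m)}{p(1-p)}\,\inf_{0\in S\subset\Lambda_m}\varphi_p(S).\label{eq:diff}
\end{align}
Fix $p\ne p_c$. Put $\eps=|p-p_c|$ and $k=\max(k_0,\lceil12/\eps\rceil)$, and let $N$ be given by Proposition~\ref{prop:crit}. Any given constant multiple of $N^d/\eps$ is at most $\ell(p)$, provided the constant $C$ of the theorem is large enough.

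\subsection{Proof of Item~\ref{it:1}}

Let $p<p_c$ and $p'=p+\eps/2$. Since $p'+3/k<p_c$, Proposition~\ref{prop:crit} forces $\pi_{p'}(N)<1/k\le\eps/12$.

Suppose that $\varphi_p(S)\ge\frac12$ whenever $0\in S\subset\Lambda_N$. The same then holds at all larger parameters, and integrating \eqref{eq:diff} over $[p,p']$ gives $\pi_{p'}(N)\ge1-e^{-\eps}\ge\eps/2$, a contradiction. Hence $\varphi_p(S)<\frac12$ for some $S\subset\Lambda_N$.

Let $m=N+1$. For $n\ge4m$, \eqref{eq:sub} gives $\pi_p(n)\le2^{2-n/m}\le2^{-n/(2m)}$. For $1\le n<4m$ we have $\pi_p(n)\le1-(1-p_c)^{2d}$. In both cases $\pi_p(n)\le e^{-cn/m}$ for a constant $c>0$, which proves Item~\ref{it:1}.

\subsection{Proof of Item~\ref{it:2}}

Let $p>p_c$ and $p'=p-3/k\ge p_c+\frac34\eps$. By \eqref{eq:mf},
\[
\pi_{p'}(N)\ge\frac34\cdot\frac{p-p_c}{p(1-p_c)}\ge\frac1k.
\]
Proposition~\ref{prop:crit}, applied at $p'$, yields
\begin{equation}\label{eq:slab}
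\bbP_p\big[0\lr[\Slab_N]\infty\big]\ge\frac9{16}\cdot\frac{p-p_c}{p(1-p_c)},
\end{equation}
and Item~\ref{it:2} follows.

\subsection{Proof of Item~\ref{it:3}}

Let $p>p_c$. As $\varphi_p(\Lambda_N)\ge1$, some $x\in\partial\Lambda_N$ is connected to $0$ in $\Lambda_N$ with probability at least $1/|\Delta\Lambda_N|$. By symmetry we may take $x_d=-N$. Put $m=2N+1$ and $H_j=\{y:jm\le y_d<(j+1)m\}$. By \eqref{eq:slab}, the Harris inequality and translation invariance, every vertex $y$ with $y_d=jm$ satisfies
\[
\bbP_p[y\lr[H_j]\infty]\ge\gamma:=\frac{\eps}{2|\Delta\Lambda_N|}.
\]

For $j\ge1$, consider the cluster of $0$ formed with the edges having at least one endpoint in $\{y_d<jm\}$. Let $\calD_j$ be the event that it is finite and meets $\{y_d=jm\}$. The events $\calD_j$ are decreasing in $j$. On $\calD_j$, pick a vertex of this cluster with $y_d=jm$. The edges inside $H_j$ are independent of those used so far, and $\calD_{j+1}$ fails if the chosen vertex is connected to infinity in $H_j$. Thus $\bbP_p[\calD_j]\le(1-\gamma)^{j-1}$.

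For $n\ge m$, a union bound over the $2d$ directions gives
\[
\bbP_p[0\lr\partial\Lambda_n,\ 0\nlr\infty]\le2d\,\bbP_p[\calD_{\lfloor n/m\rfloor}]\le8d\,e^{-\gamma n/m}.
\]
For $n<m$ the right-hand side exceeds $1$. Since $m/\gamma\le\ell(p)$, this proves Item~\ref{it:3}.

\section{Proof of the finite-size criterion}\label{sec:crit}

A large box with all its edges open is a good starting point for a renormalization, but its probability is exponentially small in its volume. We show that such boxes can be planted with density $k^{-C}$, whatever their size up to $e^k$, at the price of increasing $p$ by $2/k$. In the planted model any long path meets one of them, and this is enough to build an infinite cluster in a slab.

Throughout this section, $k$ is an integer larger than a suitable constant. We use the Harris and BK inequalities and Russo's formula (see \cite{Gri}), and the two results below.

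\paragraph{The gluing inequality} (\cite[Conjecture~1]{KN}, proved in \cite{Ant,OAI}; see \cite[Theorem~1]{Gou}). \emph{Consider a finite graph whose edges are open independently, with arbitrary probabilities in $[0,1]$. For nonempty vertex sets $O$, $A$, $T$,}
\begin{equation}\label{eq:glue}
\bbP[O\lr T]\ge\bbP[O\lr A]\,\min_{a\in A}\bbP[a\lr T].
\end{equation}
The cited statement has single vertices in place of $O$ and $T$. The form above follows by adding two new vertices, joined by edges of probability $1$ to all of $O$ and to all of $T$ respectively. Replacing $A$ by $A\cup T$ in \eqref{eq:glue} gives
\begin{equation}\label{eq:glue2}
\bbP[O\lr A,\ O\nlr T]\le\max_{a\in A}\bbP[a\nlr T].
\end{equation}

\paragraph{Pl\"unnecke's inequality} (see \cite{Pet}). \emph{If $S,Z\subset\Z^d$ are finite and nonempty and $|S+Z|\le\lambda|S|$, then the $j$-fold sumset $Z+\dots+Z$ has at most $\lambda^j|S|$ elements.}

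\subsection{A lower bound on the two-point function}

\begin{lemma}\label{lem:two}
There is an integer $C_1$ such that the following holds. Let $1\le r\le e^k$ and $p\le1-1/k$, and assume that $\pi_p(k^3r)\ge1/k$. Then for all $x,y\in\Lambda_r$,
\[
\bbP_{p+1/k}\big[x\lr[\Lambda_{k^3r}]y\big]\ge k^{-C_1}.
\]
\end{lemma}

\begin{proof}
Let $\calC_m$ be the set of vertices connected to $0$ in $\Lambda_m$, and let $\chi_m(q)=\bbE_q|\calC_m|$. Let $\calZ_m$ be the union of the images of $\calC_m$ under the $g=2^dd!$ signed permutations of the coordinates. This set has two useful properties.
\begin{itemize}
\item[(a)] If $0\lr\partial\Lambda_m$, then every $v\in\Lambda_{2m}\cap(2\Z)^d$ is a sum of $2d$ elements of $\calZ_m$. Indeed, for every $i$ and every $|j|\le m$ there is $z\in\calZ_m$ with $z_i=j$. Changing the signs of its other coordinates gives $z'\in\calZ_m$ with $z+z'=2je_i$.
\item[(b)] For every $S\subset\Z^d$ and $y\in\Z^d$, symmetry and a union bound give
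\[
\bbP_q[y\in S+\calZ_m]\le g\,\bbP_q[y\lr[y+\Lambda_m]S].
\]
\end{itemize}
Set $R=4k^2r$, $q_*=p+1/k$ and $\alpha=\chi_R(q_*)/|\Lambda_R|$.

\medskip\noindent\emph{Step 1: $\alpha\ge k^{-24d}$.} Let $0\le m\le R/2$ and $p\le q\le q_*-k^{-3}$, and put $a=1/(2d)$. We compare $\chi_{m+2r}(q+k^{-3})$ with $\chi_m(q)$.

Sample a configuration at parameter $q$, and then open each edge independently with probability $k^{-3}$. Condition on $\calC_m=S$ in the first configuration. The edges with no endpoint in $S$ keep their law. Hence a vertex $y\notin S$ is connected in $(y+\Lambda_r)\setminus S$ to a neighbour of $S\cap(y+\Lambda_r)$ with probability at least $\bbP_q[y\lr[y+\Lambda_r]S]$. In that case one additional open edge connects $y$ to $0$ in $\Lambda_{m+2r}$. Summing over all $y$, including those in $S$, we get
\[
\chi_{m+2r}(q+k^{-3})\ge k^{-3}\sum_S\bbP_q[\calC_m=S]\sum_y\bbP_q[y\lr[y+\Lambda_r]S].
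\]
By (b), the inner sum is at least $g^{-1}\bbE_q|S+\calZ_r|$. The event $0\lr\partial\Lambda_r$ has probability at least $1/k$. On this event, the $2d$-fold sumset of $\calZ_r$ has at least $|\Lambda_r|$ elements by (a), so Pl\"unnecke's inequality gives $|S+\calZ_r|\ge|S|^{1-a}|\Lambda_r|^a$. Therefore
\begin{equation}\label{eq:grow}
\chi_{m+2r}(q+k^{-3})\ge\frac{|\Lambda_r|^a}{gk^4}\,\bbE_q\big[|\calC_m|^{1-a}\big].
\end{equation}

Next we bound the tail of $|\calC_m|$. A rooted tree with at least $3j$ vertices contains two edge-disjoint subtrees with at least $j$ vertices each, one of which contains the root. To see this for $j\ge2$, take a vertex farthest from the root among those with at least $j$ descendants (itself included). Attach to it the subtrees of its children, one at a time, until there are at least $j$ vertices. This uses at most $2j-2$ vertices, and the remaining edges form the other subtree.

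Put $\kappa=\sqrt\alpha\,|\Lambda_R|\ge1$. The probability that the configuration in $\Lambda_m$ has a cluster with at least $j$ vertices is at most $|\Lambda_m|\chi_{2m}(q)/j^2\le\kappa^2/j^2$. The BK inequality thus gives
\begin{equation}\label{eq:tail}
\bbP_q[|\calC_m|\ge3j]\le\frac{\kappa^2}{j^2}\,\bbP_q[|\calC_m|\ge j].
\end{equation}
With $t=\lceil3\kappa\rceil\le4\kappa$, it follows that
\[
\bbE_q\big[(|\calC_m|-3t)_+\big]\le3\sum_{j\ge t}\bbP_q[|\calC_m|\ge3j]\le\tfrac13\chi_m(q),
\]
and so
\[
\bbE_q\big[|\calC_m|^{1-a}\big]\ge(3t)^{-a}\,\bbE_q\big[\min(|\calC_m|,3t)\big]\ge\tfrac23(12\kappa)^{-a}\chi_m(q).
\]
Inserting this in \eqref{eq:grow} and using $|\Lambda_R|\le(4k^2)^d|\Lambda_r|$, we find a constant $c>0$ such that
\[
\chi_{m+2r}(q+k^{-3})\ge c\,k^{-5}\alpha^{-1/(4d)}\,\chi_m(q).
\]
If $\alpha<k^{-24d}$, the prefactor is at least $ck\ge e$. Iterating $k^2$ times from $m=0$ and $q=p$ then gives $\chi_R(q_*)\ge e^{k^2}$. This is impossible, because $|\Lambda_R|\le(9k^2e^k)^d<e^{k^2}$.

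\medskip\noindent\emph{Step 2: from an average bound to a pointwise bound.} We now work at parameter $q_*$. Let $\beta=k^{-24d-2}$ and $D=\Lambda_{(2d+2)R}$, and define
\begin{align*}
G_0&=\big\{x\in\Lambda_R:\bbP_{q_*}[0\lr[\Lambda_R]x]\ge\alpha/2\big\},\\
G_i&=\big\{y\in\Z^d:\bbP_{q_*}[y\lr[y+\Lambda_R]G_{i-1}]\ge\beta\big\}\qquad(1\le i\le2d).
\end{align*}
Then $|G_0|\ge\alpha|\Lambda_R|/2$ and $G_i\subset\Lambda_{(i+1)R}$. By \eqref{eq:glue} and induction on $i$,
\begin{equation}\label{eq:Gi}
\bbP_{q_*}[y\lr[D]0]\ge\beta^i\alpha/2\qquad\text{for all }y\in G_i.
\end{equation}

For $Z\subset\Lambda_R$, let $E_i(Z)=(G_{i-1}+Z)\setminus G_i$, which is a subset of $D$. By (b), $\bbE_{q_*}|E_i(\calZ_R)|\le g\beta|D|$. Since $\pi_{q_*}(R)\ge1/k$, there is a value $Z$ taken by $\calZ_R$ on the event $0\lr\partial\Lambda_R$ for which
\[
\sum_{i=1}^{2d}|E_i(Z)|\le2dgk\beta|D|<|G_0|.
\]
The last inequality holds for $k$ large, by Step~1.

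Let $v\in\Lambda_{2R}\cap(2\Z)^d$. By (a), we can write $v=z_1+\dots+z_{2d}$ with $z_i\in Z$. For each $i$, at most $|E_i(Z)|$ points $x$ satisfy $x+z_1+\dots+z_i\in E_i(Z)$. Hence some $x\in G_0$ satisfies none of these $2d$ conditions. By induction, $x+z_1+\dots+z_i\in G_i$ for every $i$, and in particular $x+v\in G_{2d}$. The Harris inequality and \eqref{eq:Gi} give
\[
\bbP_{q_*}[0\lr[D]v]\ge\bbP_{q_*}[0\lr[D]v+x]\;\bbP_{q_*}[v\lr[v+\Lambda_R]v+x]\ge\beta^{2d}\alpha^2/4.
\]
Every point of $\Lambda_{2r}$ is joined to $(2\Z)^d$ by a path in $\Lambda_{2r}$ with at most $d$ edges, and this path is open with probability at least $k^{-d}$. So $\bbP_{q_*}[0\lr[D]v]\ge k^{-C_1}$ for all $v\in\Lambda_{2r}$. The lemma follows by translation, since $\Lambda_r+D\subset\Lambda_{k^3r}$.
\end{proof}

\subsection{Planting open blocks}

Given $r\ge1$, partition $\Z^d$ into the \emph{$r$-blocks} $B_z=(2r+1)z+\Lambda_r$, $z\in\Z^d$. Let $B_z^+=(2r+1)z+\Lambda_{k^3r}$. If $D$ is a union of blocks, $D^+$ denotes the union of the sets $B^+$ over the blocks $B\subset D$. Fix
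\[
\rho=k^{-C_1-3d-2}.
\]
The \emph{planted model} $\bbP^{\,r}_q$ is defined as follows. Sample Bernoulli percolation with parameter $q$. Independently, \emph{mark} each $r$-block with probability $\rho$, and open all the edges with both endpoints in the same marked block. Given the marks, this is an independent percolation in which each edge has probability $q$ or $1$, so the gluing inequality applies to it.

\begin{lemma}\label{lem:plant}
Let $r$ and $p$ be as in Lemma~\ref{lem:two}, and let $p+1/k\le q\le1-1/k$. For every union $D$ of $r$-blocks and every finite nonempty $O\subset D$,
\[
\bbP_{q+1/k}\big[O\lr[D^+]\infty\big]\ge\bbP^{\,r}_q\big[O\lr[D]\infty\big].
\]
\end{lemma}

\begin{proof}
It is enough to prove the inequality for finite $D$, with $\infty$ replaced by a nonempty set $T\subset D$. Indeed, one then applies it to the union of the blocks of $D$ that meet $\Lambda_m$, with $T=D\cap\partial\Lambda_m$, and lets $m\to\infty$.

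Consider the model on $D^+$ with edge parameter $s\in[q,1)$, in which the blocks of $D$, and no others, are marked with probability $t\in[0,\rho]$. Denote its law by $\bbP$, and let $f(s,t)=\bbP[O\lr T]$. If $X$ is an edge or a block, viewed as a set of vertices, let
\[
\calP_X=\{O\lr X,\ X\lr T,\ O\nlr T\}.
\]
This is the event that $X$ is pivotal and that $X$ is closed (for an edge) or unmarked (for a block). By Russo's formula,
\begin{equation}\label{eq:russo}
\partial_sf\ge\sum_{e\subset D^+}\bbP[\calP_e],\qquad\partial_tf\le2\sum_{B\subset D}\bbP[\calP_B].
\end{equation}
We claim that for every block $B\subset D$,
\begin{equation}\label{eq:piv}
\sum_{e\subset B^+}\bbP[\calP_e]\ge k^{-C_1}\,\bbP[\calP_B].
\end{equation}

Condition on the marks and on the set $S$ of vertices connected to $O$. We may assume that $S\cap T=\emptyset$ and that $B$ meets both $S$ and its complement, since otherwise $\calP_B$ fails. On $D^+\setminus S$ we then have an independent percolation with all edge probabilities at least $q$, and $\calP_B$ is the event that $T\lr B\setminus S$ in $D^+\setminus S$.

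Let $U$ be the set of vertices of $B^+\setminus S$ with a neighbour in $B^+\cap S$. Fix $x\in B\cap S$. A path in $B^+$ from $y\in B\setminus S$ to $x$ visits $U$ before it enters $S$. By Lemma~\ref{lem:two}, each such $y$ is therefore connected to $U$ in $D^+\setminus S$ with conditional probability at least $k^{-C_1}$. Now \eqref{eq:glue}, applied in $D^+\setminus S$, shows that the conditional probability of $T\lr U$ is at least $k^{-C_1}$ times that of $T\lr B\setminus S$. When $T\lr U$, the event $\calP_e$ occurs for some $e\subset B^+$. Averaging gives \eqref{eq:piv}.

An edge lies in at most $(2k^3)^d$ of the sets $B^+$. Hence \eqref{eq:russo} and \eqref{eq:piv} give
\[
\rho\,\partial_tf\le2\rho\,(2k^3)^dk^{C_1}\,\partial_sf\le k^{-1}\partial_sf.
\]
So $f$ is nondecreasing along the segment from $(q,\rho)$ to $(q+1/k,0)$, which is what we needed.
\end{proof}

\subsection{Choice of the scale and steering}\label{sec:seeds}

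We first fix some constants, none of which depends on $k$. Choose $\delta_0>0$ so that, for site percolation on $\Z^2$ with density $1-12\delta_0$, the origin is in an infinite open cluster with probability at least $9/10$. Choose an integer $I$ with $(1-\delta_0/2)^I\le\delta_0$, and set
\[
L=3I+13,\qquad\delta_1=\frac{\delta_0}{2\cdot5^d(L+2d)},\qquad\delta=\Big(\frac{\delta_1}{12d^2}\Big)^{d2^d}.
\]
Then define the integers
\[
w=k/\rho,\quad\mu=2w,\quad\nu=d^2\mu,\quad K=kw,\quad J=\lceil\delta^{-1}\log k\rceil,\quad N=K^{J+1}.
\]
Note that $(1-\rho)^w\le e^{-k}$ and that $N\le\exp(C_0\log^2k)\le e^k$. We prove Proposition~\ref{prop:crit} with this value of $N$. From now on, $p\le1-3/k$ and $\pi_p(N)\ge1/k$.

The events $\{\Lambda_{K^j}\lr\partial\Lambda_{K^{j+1}}\}$, $0\le j<J$, are independent, and they all occur if $0\lr\partial\Lambda_N$. Since $(1-\delta)^J\le1/k$, there is $r=K^j$ with $0\le j<J$ such that
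\begin{equation}\label{eq:scale}
\bbP_p[\Lambda_r\lr\partial\Lambda_{Kr}]\ge1-\delta.
\end{equation}
Fix this $r$, and let $n=r+\nu(2r+1)$. We have $k^3r\le n\le Kr$ and $k^3n\le Kn\le N$. In particular, the hypotheses of Lemma~\ref{lem:two} hold both for $r$ and for $n$. Put $q=p+1/k$ and $\bfP=\bbP^{\,r}_q$.

For $A\subset\Z^d$, write $B_A=\bigcup_{z\in A}B_z$. The \emph{quarter-faces} of $\Lambda_\mu$ are the $d2^d$ sets
\[
F=\{z\in\Lambda_\mu:\ z_i=\sigma_i\mu\text{ and }\sigma_jz_j\ge0\text{ for all }j\},\qquad1\le i\le d,\ \sigma\in\{\pm1\}^d.
\]
The sets $B_F$ are images of each other under symmetries of the lattice, and they cover the boundary of the box $B_{\Lambda_\mu}\subset\Lambda_{Kr}$. By \eqref{eq:scale} and the Harris inequality, for every quarter-face $F$,
\begin{equation}\label{eq:seed}
\bbP_q\big[B_0\lr[B_{\Lambda_\mu}]B_F\big]\ge1-\delta^{1/(d2^d)}=1-\frac{\delta_1}{12d^2}.
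\end{equation}

We group the blocks into \emph{cells}
\[
Q_u=(2n+1)u+\Lambda_n=B_{(2\nu+1)u+\Lambda_\nu},\qquad u\in\Z^d,
\]
and we write $Q_W=\bigcup_{u\in W}Q_u$. For $U\subset W\subset\Z^d$ with $0\in W$, define
\[
\calR(U,W)=\big\{Q_0\lr[Q_W]Q_U\big\},
\]
with the abbreviation $\calR(u,W)$ when $U=\{u\}$. Let $\calF_V$ be the $\sigma$-field generated by the Bernoulli variables of the edges with both endpoints in $Q_V$ and by the marks of the blocks in $Q_V$. The next lemma says that a cluster which reaches a cell is likely to reach the neighbouring cell, whatever has been revealed elsewhere.

\begin{lemma}\label{lem:step}
Let $V\subset W\subset\Z^d$ be finite, with $0\in W$. Let $u$ and $u'$ be neighbours such that $u'+\Lambda_2\subset W\setminus V$. Then
\[
\bfP\big[\calR(u,W)\setminus\calR(u',W)\,\big|\,\calF_V\big]\le\delta_1.
\]
\end{lemma}

\begin{proof}
All connections below are in $Q_W$, and all probabilities are conditional on $\calF_V$. Let $o=(2\nu+1)u'$ and $t_0=6d^2$, and define
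\[
\Phi(z)=\sum_{j=1}^d\big(|z_j-o_j|-(\nu-d\mu)\big)_+,\qquad A_t=\{z\in\Z^d:\Phi(z)\le d\mu+tw\}.
\]
We have $B_{A_0}\subset Q_{u'}$. Since $\Phi\le3\nu+1\le d\mu+t_0w$ on $(2\nu+1)u+\Lambda_\nu$, we also have $Q_u\subset B_{A_{t_0}}$. Finally, $A_{t_0+1}+\Lambda_\mu\subset o+\Lambda_{5\nu}$. The blocks indexed by this last set lie in $Q_{u'+\Lambda_2}$, so their edges and marks are independent of $\calF_V$. It suffices to prove that for $1\le t\le t_0$,
\begin{equation}\label{eq:onestep}
\bfP\big[Q_0\lr B_{A_t},\ Q_0\nlr B_{A_{t-1}}\big]\le\frac{\delta_1}{12d^2}+e^{-k},
\end{equation}
because the right-hand side is at most $\delta_1/t_0$. Let $M$ be the union of the marked blocks $B_z$ with $z\in A_{t+1}$.

\medskip\noindent\emph{The cluster meets $M$.} Erase the marks of the blocks indexed by $A_{t+1}$, and let $\mathcal K$ be the set of vertices connected to $Q_0$ in the resulting configuration. It is independent of the erased marks. If $Q_0\lr B_{A_t}$ and $Q_0\nlr M$ in the original configuration, then $\mathcal K$ meets $B_{A_t}$ and avoids $M$.

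The indices of the blocks met by $\mathcal K$ form a connected subset of $\Z^d$. It has at least $w$ elements, since $\mathcal K\supset Q_0$. As $\Phi$ changes by at most $1$ between neighbours, if this subset meets $A_t$ then it has at least $w$ elements in $A_{t+1}$. Therefore
\[
\bfP\big[Q_0\lr B_{A_t},\ Q_0\nlr M\big]\le(1-\rho)^w\le e^{-k}.
\]

\noindent\emph{From $M$ to the target.} For $z\in A_{t+1}$, choose $i$ maximizing $|z_i-o_i|$, and choose the signs $\sigma_j$ so that $\sigma_j(z_j-o_j)\le0$. Let $F$ be the corresponding quarter-face. Every $y\in z+F$ satisfies $|y_j-o_j|\le\max(|z_j-o_j|,\mu)$ for all $j$. As $\mu\le\nu-d\mu$, no term of $\Phi$ increases from $z$ to $y$. Moreover, if $\Phi(z)>d\mu$, then the $i$-th term exceeds $\mu$ and decreases by $\mu=2w$. In all cases, $z+F\subset A_{t-1}$.

Now condition on all the marks. Since marked blocks are fully open, \eqref{eq:seed} shows that every vertex of $M$ is connected to $B_{A_{t-1}}$ with probability at least $1-\delta_1/(12d^2)$. By \eqref{eq:glue2},
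\[
\bfP\big[Q_0\lr M,\ Q_0\nlr B_{A_{t-1}}\big]\le\frac{\delta_1}{12d^2}.
\]
Adding the two estimates gives \eqref{eq:onestep}.
\end{proof}

\subsection{Renormalization}\label{sec:renorm}

\begin{lemma}\label{lem:renorm}
With $\bfP$-probability at least $9/10$, the cell $Q_0$ is connected to infinity in $Q_{\Slab_4}$.
\end{lemma}

\begin{proof}
We view $\Z^2$ as $\Z^2\times\{0\}^{d-2}$ and call its elements \emph{sites}. For a site $x$, let $\square_x=Lx+\Lambda_4$. For neighbouring sites $x$ and $y$, write a point of $\Z^d$ as $Lx+t(y-x)+u^\perp$ with $u^\perp$ orthogonal to $y-x$, and put $s=\|u^\perp\|_\infty$. In these coordinates, define the \emph{corridor} and its \emph{stubs} by
\[
H_{xy}=\{5\le t\le L-5,\ s\le4\},\qquad H^i_{xy}=\{5\le t\le3i+4,\ s\le2\}\quad(0\le i\le I+1).
\]
Thus $H_{xy}=H_{yx}$ and $H^0_{xy}=\emptyset$. The boxes $\square_x$ and the corridors are pairwise disjoint subsets of $\Slab_4$.

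\medskip\noindent\emph{The exploration.} We examine sites one at a time and declare each of them good or bad. We keep track of a finite set $V\subset\Z^d$, initially empty, such that the variables revealed so far are those generating $\calF_V$. What is revealed next will depend only on what is already revealed. Hence, given the past, the remaining variables have their original law, and we treat $V$ as deterministic at each step.

The first site to be examined is $0$. Afterwards we choose, by a fixed rule, an unexamined site $x$ with a good neighbour $v$, and we stop if there is none. To examine $x$, reveal
\[
V'=V\cup H_{vx}\cup\square_x\qquad(V'=\square_0\text{ if }x=0).
\]
Then do the following separately for each unexamined neighbour $y$ of $x$. Put
\[
V_i=V'\cup H^i_{xy},\qquad W=V'\cup H_{xy}\cup\square_y.
\]
Reveal $V_0,V_1,\dots,V_{I-1}$ in turn, stopping at the first $i$ for which
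\begin{equation}\label{eq:stop}
\bfP[\calR(Ly,W)\mid\calF_{V_i}]\ge1-\delta_0.
\end{equation}
The site $x$ is \emph{good} if such an index $i<I$ is found for every $y$. Finally, add everything that has been revealed to $V$.

When the examination of $x$ begins, $V$ is disjoint from $\square_x$, and $V'$ is disjoint from $H_{xy}\cup\square_y$ for each unexamined neighbour $y$. At that time we also have
\begin{equation}\label{eq:inv}
\bfP[\calR(Lx,V')\mid\calF_V]\ge1-\delta_0.
\end{equation}
This is trivial for $x=0$. Otherwise, \eqref{eq:stop} held for the pair $(v,x)$ when $v$ was examined. Nothing more of $H_{vx}\cup\square_x$ has been revealed since. So the event tested then is independent of the variables revealed in the meantime, and it is contained in $\calR(Lx,V')$.

\medskip\noindent\emph{Sites are likely to be good.} Fix an unexamined neighbour $y$ of $x$. For $1\le i\le I$, let
\[
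X_i=\{t=3i+4,\ s\le2\},\qquad\calE_i=\calR(X_i,V_i)\in\calF_{V_i}.
\]
Within $V_{I+1}$, the stub $H^{I+1}_{xy}$ is adjacent to $V'$ only at its end $t=5$. Consequently $\calE_1\supset\dots\supset\calE_I$ and $\calR(X_I,V_{I+1})=\calE_I$.

The axis $\{0\le t\le3I+4,\ s=0\}$ leads from $Lx$ to $X_I$, and each of its points $u'$ satisfies $u'+\Lambda_2\subset V_{I+1}\setminus V$. Applying Lemma~\ref{lem:step} along it and using \eqref{eq:inv}, we get
\begin{equation}\label{eq:reach}
\bfP[\calE_I\mid\calF_V]\ge1-\delta_0-L\delta_1\ge1-2\delta_0.
\end{equation}

Next let $0\le i<I$. Each of the $5^{d-1}$ points of $X_{i+1}$ is joined to $Ly$ by a path of at most $L+2d$ steps in $\{3i+7\le t\le L,\ s\le2\}$. Each point $u'$ of this region satisfies $u'+\Lambda_2\subset W\setminus V_i$. By Lemma~\ref{lem:step} and the choice of $\delta_1$,
\[
\bfP[\calR(Ly,W)\mid\calF_{V_i}]\ge\bfP[\calE_{i+1}\mid\calF_{V_i}]-\delta_0/2.
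\]
Hence $\bfP[\calE_{i+1}\mid\calF_{V_i}]\le1-\delta_0/2$ whenever \eqref{eq:stop} fails at $i$. Conditioning successively on $\calF_{V_{I-1}},\dots,\calF_{V_0}$, we obtain
\[
\bfP\big[\calE_I\text{ occurs and \eqref{eq:stop} fails for all }i<I\,\big|\,\calF_V\big]\le(1-\delta_0/2)^I\le\delta_0.
\]
Together with \eqref{eq:reach}, this shows that the search for $i$ fails with conditional probability at most $3\delta_0$. There are at most four neighbours $y$, so $x$ is good with probability at least $1-12\delta_0$ given the past.

\medskip\noindent\emph{End of the proof.} By the standard coupling for such explorations \cite[Lemma~1]{GM}, the set of good sites stochastically dominates the cluster of the origin in site percolation with density $1-12\delta_0$. It is therefore infinite with probability at least $9/10$.

When a site $x\ne0$ is examined, the conditional probability in \eqref{eq:inv} is positive. This implies that $Q_0$ is already connected in $Q_V$ to a neighbour of $Q_{H_{vx}\cup\square_x}$. If infinitely many sites are examined, $Q_0$ is thus connected to infinity in $Q_{\Slab_4}$.
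\end{proof}

\subsection{Proof of Proposition~\ref{prop:crit}}

Since $k^3r\le n$, enlarging the $r$-blocks of $Q_{\Slab_4}$ gives a subset of $Q_{\Slab_5}$. Lemmas~\ref{lem:renorm} and~\ref{lem:plant} thus yield, for ordinary Bernoulli percolation,
\begin{equation}\label{eq:cell}
\bbP_{p+2/k}\big[Q_0\lr[Q_{\Slab_5}]\infty\big]\ge\tfrac9{10}.
\end{equation}

To replace $Q_0$ by the origin, we plant a second time. Consider $\bbP^{\,n}_{p+2/k}$, whose blocks are the cells. Let $D=Q_{\Slab_{w+5}}$, and let $M$ be the union of the marked cells $Q_u$ with $u\in\Lambda_w$. We have $Q_{\Lambda_w}\subset\Lambda_N$. If $0\lr\partial\Lambda_N$ before the marks are added, then the cluster of $0$ in $Q_{\Lambda_w}$ meets at least $w$ cells. Hence
\[
\bbP^{\,n}_{p+2/k}[0\lr[D]M]\ge(1-e^{-k})\,\pi_p(N).
\]
Given the marks, each vertex of $M$ is connected to infinity in $D$ with probability at least $9/10$, by \eqref{eq:cell} and translation invariance. Apply \eqref{eq:glue} conditionally on the marks, in the graph $D\cap\Lambda_m$ with target $D\cap\partial\Lambda_m$, and let $m\to\infty$. This gives
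\[
\bbP^{\,n}_{p+2/k}[0\lr[D]\infty]\ge\tfrac9{10}(1-e^{-k})\,\pi_p(N)\ge\tfrac34\,\pi_p(N).
\]
Finally, $(w+5)(2n+1)+k^3n\le Kn\le N$, so the union of the enlarged $n$-blocks of $D$ is contained in $\Slab_N$. Lemma~\ref{lem:plant}, applied with $n$ in place of $r$, gives
\[
\bbP_{p+3/k}\big[0\lr[\Slab_N]\infty\big]\ge\tfrac34\,\pi_p(N).
\]
This proves Proposition~\ref{prop:crit}, and with it Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{DKT20}\small

\bibitem[AB87]{AB} M. Aizenman and D. J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108 (1987), 489--526.

\bibitem[AG91]{AG} M. Aizenman and G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63 (1991), 817--835.

\bibitem[Ant26]{Ant} Anthropic. $\theta(p_c)=0$ for Bernoulli bond percolation on $\Z^d$ in all dimensions $d\ge2$, in Lean~4 / Mathlib. \texttt{github.com/anthropics/formal-math}, 2026.

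\bibitem[Bla26]{BR} A. Blanc-Renaudie. Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$. arXiv:2610.10502.

\bibitem[CCN87]{CCN} J. T. Chayes, L. Chayes and C. M. Newman. Bernoulli percolation above threshold: an invasion percolation analysis. \emph{Ann. Probab.} 15 (1987), 1272--1287.

\bibitem[Cer15]{Cerf} R. Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. \emph{Ann. Probab.} 43 (2015), 2458--2480.

\bibitem[DKT19]{DKT} H. Duminil-Copin, G. Kozma and V. Tassion. Upper bounds on the percolation correlation length. arXiv:1902.03207.

\bibitem[DT15]{DT} H. Duminil-Copin and V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation on $\Z^d$. arXiv:1502.03051.

\bibitem[GHL26]{GHL} C. Gu, T. Hutchcroft and X. Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115.

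\bibitem[GM90]{GM} G. R. Grimmett and J. M. Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430 (1990), 439--457.

\bibitem[Gou26]{Gou} J.-B. Gou\'er\'e. On the proof of the Kozma--Nitzan conjecture. arXiv:2610.30063.

\bibitem[Gri99]{Gri} G. Grimmett. \emph{Percolation}. Second edition, Springer, 1999.

\bibitem[Har90]{Hara} T. Hara. Mean-field critical behaviour for correlation length for percolation in high dimensions. \emph{Probab. Theory Related Fields} 86 (1990), 337--385.

\bibitem[Hut21]{Hut} T. Hutchcroft. Power-law bounds for critical long-range percolation below the upper-critical dimension. \emph{Probab. Theory Related Fields} 181 (2021), 533--570.

\bibitem[Kes87]{Kes} H. Kesten. Scaling relations for 2D-percolation. \emph{Comm. Math. Phys.} 109 (1987), 109--156.

\bibitem[KN24]{KN} G. Kozma and S. Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.

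\bibitem[Men86]{Men} M. V. Menshikov. Coincidence of critical points in percolation problems. \emph{Dokl. Akad. Nauk SSSR} 288 (1986), 1308--1311.

\bibitem[Ope26]{OAI} OpenAI. Critical bond and site percolation on the cubic lattice. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[Pet12]{Pet} G. Petridis. New proofs of Pl\"unnecke-type estimates for product sets in groups. \emph{Combinatorica} 32 (2012), 721--733.

\end{thebibliography}

\end{document}
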